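# The Zehavi–Itai conjecture is false, but k‑connectivity has logarithmic certificates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zehavi and Itai conjectured in 1989 that every k‑connected graph has k independent spanning trees rooted at any prescribed vertex. This is known for k ≤ 4. We disprove it for every k ≥ 6, by an explicit graph on k + 73 vertices. Independent spanning trees therefore cannot serve as a general certificate of k‑connectivity. We also give a certificate that always exists: for every fixed k, k‑connectivity can be certified with O(log n) bits per vertex and checked locally. This size is optimal for k ≥ 3.

## 1. Introduction

Graphs are finite, simple and undirected. Spanning trees T₁, …, T_k are *independent with root r* if, for every vertex v ≠ r, their k paths from v to r are distinct and internally vertex-disjoint.

Preißer and Schmidt [PS] ask for a small, easily verified certificate that a graph is k‑connected, and note that the problem seems open even for fixed k. In their setting, the forests of a maximal adjacency ordering give edge-disjoint paths directly, while their vertex-disjoint paths are rerouted from forest to forest. One would like k fixed trees from which vertex-disjoint paths can simply be read off. That is the subject of a well-known conjecture.

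**Conjecture (Zehavi and Itai [ZI]).** Every k‑connected graph has k independent spanning trees rooted at any prescribed vertex.

### Previous results

The conjecture was proved for k = 2 by Itai and Rodeh [IR], for k = 3 by Cheriyan and Maheshwari [CM] and by Zehavi and Itai [ZI], and for k = 4 by Curran, Lee and Yu [CLY]. It holds for planar graphs [H2] and for random graphs over a wide range of densities [DFKPY]; see also [HLMPW]. Every k‑connected graph on n vertices has Ω(k/log² n) independent spanning trees [CGGHK]. Huck [H1] disproved the analogue for directed graphs. The undirected conjecture was still listed as open for all k ≥ 5 in November 2026 [M].

In a *local certification*, each vertex of a connected n‑vertex graph has a distinct O(log n)-bit identifier and receives a label. Each vertex accepts or rejects after seeing its identifier, its label and its neighbours' labels. Some labelling must be accepted at all vertices if and only if the graph has the property in question.

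Bousquet, Feuilloley and Pierron [BFP] certified k‑connectivity with O(log n)-bit labels for k ≤ 3. Their Open Question 58 asks whether this is possible for k ≥ 4. Chang, Lee and Tsai [CLT] obtained O(k³√n log^{2.5} n) bits for those k for which the Zehavi–Itai conjecture holds. They also proved a lower bound of Ω((log n)/k) for k ≥ 3.

### New results

**Theorem 1.** Let k ≥ 6.

1. There is a k‑connected graph on k + 73 vertices with a vertex that is not the root of k independent spanning trees.
2. There is a k‑connected graph on 2k + 144 vertices in which no vertex is the root of k independent spanning trees. This remains true if "distinct" is dropped from the definition of independence.

The only case of the conjecture left open is k = 5.

**Theorem 2.** For every fixed k, k‑connectivity has a local certification with O(log n) bits per vertex.

Theorem 2 answers the question of [BFP] and matches the lower bound of [CLT]. For fixed k it also gives a certificate of the kind requested in [PS]. Its total size is O(n log n) bits, the same order as k spanning trees, and checking it consists mainly of counting degrees. The hidden constant is doubly exponential in k.

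Sections 2–4 prove Theorem 1 by hand. The counterexample is a ring of six identical blocks, with two edges between consecutive blocks and one twist, like a Möbius band. The blocks force the trees to use the two edges alternately, and the twist makes this impossible. Section 5 proves Theorem 2 and can be read independently.

## 2. The construction

Throughout, i ∈ {0,1} and i′ = 1 − i.

### The block

The *block* has the twelve vertices

a₀, a₁, b₀, b₁, g, h, f₀, f₁, m, w, d₀, d₁

and 29 edges, given by the following table.

| vertex | neighbours in the block |
|---|---|
| a_i | a_{i′}, b₀, b₁, f_i |
| b_i | a₀, a₁, b_{i′}, f_i, g |
| g | b₀, b₁, f₀, f₁, h |
| h | g, f₀, f₁, m, w |
| f_i | a_i, b_i, g, h, m, d_i |
| m | f₀, f₁, h, w, d₀, d₁ |
| w | h, m, d₀, d₁ |
| d_i | d_{i′}, f_i, m, w |

We call a₀, a₁, d₀, d₁ the *ports*. Two separation properties of the block can be read from the table.

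- **(S1)** {f₀, f₁, g} separates {a₀, a₁, b₀, b₁} from {h, m, w, d₀, d₁}.
- **(S2)** {f₀, f₁, h} separates {a₀, a₁, b₀, b₁, g} from {m, w, d₀, d₁}.

Put

X = {w, d₀, d₁} and Y = {a₀, a₁, b₀, b₁, g, h, w}.

### The ring

Take six copies B^t of the block, for t ∈ ℤ₆. Superscripts indicate the copy. Add the *link edges*

- d_i^t a_i^{t+1} for t = 0, 1, 2, 3, 4 and i = 0, 1;
- d_i^5 a_{i′}^0 for i = 0, 1 (the twist).

Call the resulting 72‑vertex graph H. Exactly four edges leave each block, one at each port.

The elements of ℤ₆ also serve as *colours*. The set of *sinks* of colour c is

S_c = X^{c−1} ∪ Y^c.

A vertex *needs* colour c if it is not in S_c.

When working in a block B^t, we omit superscripts and write **x = t + 1** and **y = t**. In this block the sinks of colour x form the set X, and those of colour y form the set Y. The four *through colours* t + 2, …, t + 5 have no sinks in B^t.

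**Proposition 3.** For every vertex v of H there are paths from v to S_c, one for each colour c that v needs, which pairwise meet only in v.

*Proof.* Let v ∈ B^t. The following table gives paths in the block from v to the four ports. It also gives paths to X and to Y when v needs those colours. The initial vertex v is omitted. In the rows for g, h, m and w, take i = 0.

| v | to a_i | to a_{i′} | to d_i | to d_{i′} | to X | to Y |
|---|---|---|---|---|---|---|
| a_i | trivial | a_{i′} | f_i d_i | b_{i′} f_{i′} d_{i′} | b_i g h w | – |
| b_i | a_i | a_{i′} | f_i d_i | b_{i′} f_{i′} d_{i′} | g h w | – |
| g | b_i a_i | b_{i′} a_{i′} | f_i d_i | f_{i′} d_{i′} | h w | – |
| h | g b_i a_i | f_{i′} a_{i′} | f_i d_i | m d_{i′} | w | – |
| f_i | a_i | b_i a_{i′} | d_i | m d_{i′} | h w | g |
| m | f_i a_i | f_{i′} a_{i′} | d_i | d_{i′} | w | h |
| w | m f_i a_i | h f_{i′} a_{i′} | d_i | d_{i′} | – | – |
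| d_i | f_i a_i | m f_{i′} a_{i′} | trivial | d_{i′} | – | w |

The paths in each row meet only in v. We extend the four paths to the ports, using link edges and the two disjoint paths a₀f₀d₀ and a₁f₁d₁ in the other blocks.

Extend the two paths ending at d₀ and d₁ through B^{t+1} to its d‑ports, which lie in S_{t+2}. Stop one there. Continue the other to a d‑port of B^{t+2}, which lies in S_{t+3}.

Extend the two paths ending at a₀ and a₁ through B^{t−1} to its a‑ports, which lie in S_{t+5}. Stop one there. Continue the other to an a‑port of B^{t−2}, which lies in S_{t+4}.

The five blocks involved are distinct, so the paths still meet only in v. ∎

## 3. The paths cannot be chosen consistently

A *routing* of H assigns a path P_c(v) to every vertex v and every colour c that v needs. The path starts at v, and its last vertex is its only vertex in S_c. Two conditions must hold.

- **Consistency.** If u lies on P_c(v) and needs c, then P_c(u) is the part of P_c(v) from u onwards.
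- **Disjointness.** For each v, the paths P_c(v) pairwise meet only in v.

**Proposition 4.** H has no routing.

For the rest of this section, suppose that a routing is given.

### Port labels

Fix a block B^t and a vertex v in it. The four paths of v in the through colours must leave the block, and they are edge-disjoint. So each uses exactly one of the four link edges at B^t, and never returns to B^t. The paths P_x(v) and P_y(v), when defined, use none of these edges and stay in the block.

If P_c(v) leaves through the port p, then P_c(p) starts with the link edge at p, by consistency. By disjointness at p, only one colour has this property. Hence the colour leaving through p does not depend on v. Call it the *label* of p. The four labels are the four through colours.

Write P[v,p] for the part inside the block of the path of v that leaves through p. It is a v–p path, and is trivial if v = p. We have shown the following.

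> For each v in the block, the four paths P[v,p], together with P_x(v) and P_y(v) when defined, lie in the block and pairwise meet only in v.

In particular, a port p ≠ v lies on none of these paths except P[v,p]. Consequently

**(1)** P_x(v) ends at w, and P_y(v) ends in {b₀, b₁, g, h, w}.

Also, if u lies on P[v,p], then P[u,p] is the part of P[v,p] from u onwards.

### Two properties of a block

**Lemma 5.** In every block and for each i, the path P_x(a_i) contains b_i, g, h and w, and the path P[a_i, d_{i′}] contains b_{i′}.

*Proof.* Consider the three paths P[a_i,d₀], P[a_i,d₁] and P_x(a_i). They end at d₀, d₁ and w respectively. By (S1), each contains exactly one of f₀, f₁, g. By (S2), each contains exactly one of f₀, f₁, h. So the path containing g also contains h.

After its vertex in {f₀, f₁, h}, each path stays in {m, w, d₀, d₁} and avoids the ends of the other two. It therefore reaches its own end either directly or through m. At most one path uses m, so at least two go directly.

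The only edges between {f₀, f₁, h} and {d₀, d₁, w} are f₀d₀, f₁d₁ and hw. Two of the paths follow this pairing, so the third does too. Thus P[a_i,d_j] contains f_j for j = 0, 1, and P_x(a_i) contains g, h and w.

Before its vertex in {f₀, f₁, g}, each path stays in {a₀, a₁, b₀, b₁}, and it avoids the port a_{i′}. So the predecessor of f_{i′} on P[a_i,d_{i′}] is b_{i′}. The predecessor of g on P_x(a_i) is b₀ or b₁, and by disjointness it is b_i. ∎

**Lemma 6.** In every block, P_y(d₀) and P_y(d₁) end in {g, h, w}.

*Proof.* Suppose not. By (1), for some d ∈ {d₀, d₁} and some i, the path P_y(d) ends at b_i. The only neighbour of b_i outside Y is f_i. So P_y(d) ends with the edge f_i b_i, and this edge is the whole of P_y(f_i). We examine the paths of g, f_i and d in turn.

*The paths of g.* By (S2), the three paths P[g,d₀], P[g,d₁] and P_x(g) together contain f₀, f₁ and h. The other neighbours of g are b₀ and b₁. Hence

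**(2)** the second vertices of P[g,a₀] and P[g,a₁] are b₀ and b₁, in some order.

*The paths of f_i.* This vertex has degree six and needs six colours, so each of its edges starts one of its paths. The edge f_i a_i is P[f_i,a_i], and the edge f_i b_i is P_y(f_i). Let Q be the path starting with f_i g. We claim that Q = P[f_i,a_{i′}].

Otherwise, the second vertex of P[f_i,a_{i′}] lies in {h, m, d_i}. This path avoids g, so by (S1) it contains f_{i′}. The path Q then ends in {w, d₀, d₁}, so by (S2) it must pass through f_{i′} or h after g. But f_{i′} lies on P[f_i,a_{i′}], and h is the second vertex of another path of f_i. This proves the claim.

It follows that P[g,a_{i′}] is a part of Q, and so it avoids b_i. By (2),

**(3)** the second vertex of P[g,a_i] is b_i.

*The paths of d.* Recall that P_y(d) contains f_i and b_i. We deduce in order:

- P[d,a_i] avoids f_i, b_i and a_{i′}, so it enters a_i from b_{i′}.
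- P[d,a_{i′}] avoids b_i, b_{i′} and a_i, so it enters a_{i′} from f_{i′}.
- P[d,a_i] therefore also avoids f_{i′}, so it enters b_{i′} from g.

By consistency, P[g,a_i] = g b_{i′} a_i. This contradicts (3). ∎

### The direction of each colour

**Lemma 7.** The d‑ports of B^t have labels t + 2 and t + 3, in some order.

*Proof.* Two of the colours t + 2, t + 3, t + 4, t + 5 label d‑ports, and two label a‑ports. Suppose the d‑ports do not have the first two. Then there is s ∈ {t+2, t+3, t+4} such that s labels an a‑port and s + 1 labels a d‑port.

Take any v ∈ B^t. After leaving B^t, the paths P_{s+1}(v) and P_s(v) stay in the linear chain of blocks B^{t+1}, …, B^{t+5}.

The path P_{s+1}(v) enters this chain in B^{t+1} and ends in S_{s+1} ⊆ B^s ∪ B^{s+1}. So it visits an a‑port of B^s. In B^s we have x = s + 1. By consistency and Lemma 5, the path contains all of g^s, h^s and w^s.

The path P_s(v) enters the chain in B^{t+5} and ends in S_s ⊆ B^{s−1} ∪ B^s. So it visits a d‑port of B^s. In B^s we have y = s. By consistency and Lemma 6, the path ends at one of g^s, h^s and w^s.

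This contradicts disjointness at v. ∎

### The parity obstruction

*Proof of Proposition 4.* Let σ_t ∈ {0,1} be the index of the d‑port of B^t labelled t + 3. Put τ₅ = 1, and τ_t = 0 for the other five values of t.

Take v ∈ B^t, and let i = σ_t + τ_t mod 2. The path P_{t+3}(v) enters B^{t+1} at a_i. By Lemma 7, P_{t+2}(v) enters it at a_{i′}.

Now work in B^{t+1}, where x = t + 2. By Lemma 5, P_{t+2}(v) contains b_{i′}. By Lemma 7, the d‑ports of this block have labels t + 3 and t + 4. If d_{i′} had label t + 3, then P_{t+3}(v) would contain P[a_i,d_{i′}]. By Lemma 5 it would then contain b_{i′}, contradicting disjointness. So d_{i′} has label t + 4. In other words,

σ_{t+1} ≡ σ_t + τ_t + 1 (mod 2).

Summing over the six values of t gives 0 ≡ 1 + 6 (mod 2), a contradiction. ∎

## 4. Proof of Theorem 1

Let k ≥ 6. Form H⁺ from H by adding a clique R = {r₀, …, r_{k−1}}. For c ≤ 5, join r_c to all of S_c. For c ≥ 6, join r_c to all of H.

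Every v ∈ V(H) has k paths in H⁺ to distinct vertices of R, pairwise meeting only in v. Use the edge v r_c when it exists, and otherwise extend the path of Proposition 3 by one edge. Therefore:

**(4)** After fewer than k vertices are deleted from H⁺, every remaining vertex of H still has a path to a remaining vertex of R.

Since R is a clique, what remains of H⁺ is connected.

**Part 1.** Let G be H⁺ together with a new vertex r adjacent to all of R. Then G has k + 73 vertices, and it is k‑connected by (4).

Suppose G has k independent spanning trees with root r. For v ∈ V(H), the k tree paths from v to r all meet R, and they are internally disjoint. So each contains exactly one vertex of R, followed immediately by r.

If the path in a tree T uses r_c, then the r_c–r path in T is the edge r_c r. By distinctness, only one tree has this property. Call it T_c. Thus, for every v ∈ V(H), the path from v in T_c stays in H until it steps to r_c.

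For c ≤ 5, the vertex before r_c lies in S_c. For each v that needs c, let P_c(v) be its path in T_c, cut off at the first vertex in S_c. These paths are consistent because T_c is a tree, and they satisfy disjointness because the trees are independent. They form a routing of H, contradicting Proposition 4.

**Part 2.** Take two copies of H⁺, with cliques R and R′, and add the k edges r_c r′_c. This graph has 2k + 144 vertices. Deleting fewer than k vertices leaves each copy connected, by (4), and leaves one of the added edges. So the graph is k‑connected.

Suppose it has k spanning trees whose paths to a root ρ are internally disjoint. By symmetry, assume that ρ lies in the second copy. Let v lie in the first copy of H. Each of its k tree paths contains exactly one vertex r_c of R, followed immediately by r′_c.

If r′_c ≠ ρ, then at most one tree has r′_c as the parent of r_c. Otherwise two r_c–ρ paths would share the internal vertex r′_c. So for all but at most one c, the tree in which v uses r_c does not depend on v. By elimination, the same holds for the remaining c. We obtain a routing of H as in Part 1, a contradiction. ∎

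## 5. A certificate that always exists

We repeatedly connect a constant fraction of a set of terminals to a smaller terminal set, so that O(log n) rounds suffice. We keep the connections of one round disjoint, so that a round costs only O(1) bits per edge.

Testing connectivity through fans goes back to Even [E]. The reduction of the terminal set is inspired by the spider decompositions of Klein and Ravi [KR] and of Chuzhoy and Khanna [CK].

For s ∉ U, a *j‑fan from s to U* consists of j paths from s to distinct vertices of U, its *ends*. The paths pairwise meet only in s and have no internal vertex in U. The *body* of the fan consists of s and all internal vertices. We use two standard results.

- **Fan augmentation** (Menger's theorem and Perfect [P]). Suppose G is k‑connected, |U| ≥ k and j < k. For every j‑fan from s to U, there is a (j+1)-fan from s to U whose ends include the old ends.
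- **Sparsification** (Nagamochi and Ibaraki [NI]). Every k‑connected graph has a k‑connected spanning subgraph that is a union of k forests. One may take the first k forests of a maximal adjacency ordering.

**Lemma 8.** For 0 ≤ j ≤ k and 0 < η ≤ 1 there is δ = δ(j,η) > 0 with the following property. Let G = (V,E) be k‑connected, and let T ⊆ V with |T| > k. Then there are A ⊆ T and Z ⊆ V∖T with

|A| ≥ δ|T| and |Z| ≤ η|A|,

and j‑fans from the vertices of A to (T∖A) ∪ Z, one for each vertex of A, whose bodies are pairwise disjoint.

*Proof.* For j = 0, take A = T and Z = ∅.

To pass from j < k to j + 1, put M = ⌈2/η⌉ and η′ = η/(6M). Take A, Z and j‑fans for the parameter η′, and put U = (T∖A) ∪ Z.

*Step 1: augment the fans.* Initially, let W_s be the body of the fan of s. Process the vertices s ∈ A one at a time.

The old fan of s is a fan to the set U ∪ ⋃_{u∈A∖{s}} W_u. This set contains T∖{s}, so it has at least k vertices. Augment the fan to a (j+1)-fan to this set, keeping its old ends. Let e_s be the new end, and add the new body to W_s.

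Throughout this process, the sets W_s are connected, pairwise disjoint and disjoint from U. Each W_s meets T only in s.

*Step 2: choose candidates.* If e_s ∉ U, define p(s) ≠ s by e_s ∈ W_{p(s)}. Consider the graph on A with the edges s p(s). Each of its subgraphs has at most as many edges as vertices, so it is 3‑colourable. Choose an independent set A₁ in it with |A₁| ≥ |A|/3.

We will *keep* some of the vertices of A₁. First, keep every s ∈ A₁ with e_s ∈ U.

*Step 3: extend the other new paths.* For each u ∈ A∖A₁, take a spanning tree of G[W_u] rooted at u. For every s ∈ A₁ with p(s) = u, place a token, owned by s, at e_s.

As long as possible, choose a deepest vertex z ≠ u whose subtree holds q ≥ 2 tokens. The subtree of each child of z holds at most one token. So the tree paths from these q tokens to z meet only in z. There are two cases.

- If q ≥ M, add z to Z. Extend the new paths of all q owners along the tree to z, and keep all q owners.
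- If q < M, choose two owners s and s′. Extend the new path of s along the tree from e_s to e_{s′}, and then backwards along the new path of s′ to s′. Of these q owners, keep only s.

Then delete the subtree of z and its tokens.

When no such z remains, the tree paths from the remaining tokens to u meet only in u. Extend the new paths of their owners to u, and keep these owners.

*Step 4: check the result.* Let A′ be the set of kept vertices, and let Z′ be the enlarged set Z.

Every extended path ends in (T∖A′) ∪ Z′. Its end lies outside U, so it differs from the j old ends. The extensions use disjoint parts of the trees, apart from common ends. A set W_{s′} used in the second case is used only once, and its owner s′ is not kept. So the kept vertices have (j+1)-fans to (T∖A′) ∪ Z′ with pairwise disjoint bodies.

At least a 1/M fraction of A₁ is kept, so |A′| ≥ |A|/(3M). Each new vertex of Z′ accounts for at least M kept vertices. Hence

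|Z′| ≤ η′|A| + |A′|/M ≤ (3Mη′ + 1/M)|A′| ≤ η|A′|.

We may take δ(j+1,η) = δ(j,η′)/(3M). ∎

A *round from T to T′* is a set of edges, each given one direction and one of k colours, that satisfies three local conditions.

1. Each vertex of T∖T′ has no incoming edge, and exactly one outgoing edge of each colour.
2. Each vertex of T′ has no outgoing edge, and all its incoming edges have the same colour.
3. Every other vertex either has no edge of the round, or has exactly one incoming and one outgoing edge, both of the same colour.

**Lemma 9.**

(a) If there is a round from T to T′, then every vertex of T∖T′ has a k‑fan to T′.

(b) There is ε = ε(k) > 0 such that, in every k‑connected graph, every set T with |T| > k has a round to some T′ with |T′| ≤ (1 − ε)|T|.

*Proof.* (a) Start at s ∈ T∖T′ and follow one colour. The conditions on incoming edges prevent the walk from repeating a vertex or entering T∖T′. So it ends in T′. Walks of different colours meet only in s, because every vertex outside T∖T′ sees at most one colour.

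(b) Apply Lemma 8 with j = k and η = k!/(2k^k). Colour the vertices independently and uniformly with k colours. The ends of a given fan receive distinct colours with probability 2η. Fix a colouring for which this happens for a set A* ⊆ A with |A*| ≥ 2η|A|.

Put T′ = (T∖A*) ∪ Z. Then

|T′| ≤ |T| − η|A| ≤ (1 − ηδ)|T|.

For each s ∈ A*, direct the paths of its fan away from s, and give each path the colour of its end. The bodies are pairwise disjoint and avoid T′, so this is a round from T to T′. ∎

*Proof of Theorem 2.*

**The certificate.** Let G = (V,E) be k‑connected. Take a k‑connected spanning subgraph G₀ that is a union of k forests. By Lemma 9(b), applied in G₀, there are sets

V = V₀, V₁, …, V_L, with L = O_k(log n) and |V_L| ≤ k,

and a round from V_ℓ to V_{ℓ+1} for every ℓ < L. For each pair s, t of vertices in V_L, also choose k internally disjoint s–t paths in G₀, directed from s to t.

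The certificate records these sets, rounds and paths. This takes L + 1 bits per vertex and O_k(L + 1) bits per edge of G₀.

Root the k forests, and store the data of each edge at its child end, together with the identifier of the other end. Each vertex stores at most k edges. Each label also contains the vertex's own identifier, the number L, and the list of identifiers of V_L. The labels have O_k(log n) bits.

**The checks.** Each vertex verifies the following.

- Its degree is at least k, its recorded identifier is correct, and it belongs to V₀.
- It agrees with its neighbours on L and on the list. If it belongs to V_L, it appears in the list.
- Each edge it stores leads to a neighbour, and no incident edge is stored twice. Both ends of an edge therefore read the same data.
- It satisfies the local conditions of every round.
- For each listed pair s, t, it satisfies its condition in the corresponding path system. Here s has indegree 0 and outdegree k, and t has outdegree 0. Every other vertex has indegree equal to its outdegree and at most 1.

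The certificate constructed above passes all these checks.

**Soundness.** Suppose all vertices accept. The degree check gives n > k. Let Q ⊆ V with |Q| < k.

By Lemma 9(a), every vertex of V_ℓ∖Q either lies in V_{ℓ+1} or has a path in G − Q to V_{ℓ+1}∖Q. So every vertex of G − Q has a path in G − Q to V_L∖Q.

By the last check, any two vertices of V_L∖Q are joined by k internally disjoint paths, and one of these avoids Q. Hence G − Q is connected, and G is k‑connected. ∎

## 6. What remains open

Our construction needs six colours, and we do not decide the conjecture for k = 5. It rules out k independent trees but gives no larger deficit, so every k‑connected graph might still have Ω(k) of them. It does not address the edge-disjoint version of the conjecture [IR]. Finally, Theorem 2 bounds the size of the certificate; we do not give a linear-time algorithm for finding it.
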